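\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{expl}[thm]{Example}
\newtheorem{say}[thm]{}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pH}{{}^{\mathrm p}\!H}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\codim}{codim}
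\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\tr}{tr}

\title{Essential dimension of isogenies after base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound from below the degree of a base change that lowers the essential
dimension of an isogeny of abelian varieties, in any characteristic. The bound
is optimal at every odd prime different from the characteristic. For instance,
if $m$ is odd and invertible, then lowering the essential dimension of
multiplication by $m$ by $j$ requires a degree divisible by $m^{2j}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon \tilde B\to B$ be a finite cover of a projective variety over an
algebraically closed field $k$. Its {\it essential dimension} $\ed(f)$ is the
least transcendence degree over $k$ of a subfield of $k(B)$ over which the
generic fiber of $f$ is defined. A {\it base change of degree $n$} is a
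surjective morphism of projective varieties $X\to B$ with $[k(X):k(B)]=n$, and
$f_X$ denotes the pull-back of $f$ to $X$. For a prime $\ell$, the minimum of
$\ed(f_X)$ over all base changes of degree prime to $\ell$ is written
$\ed(f;\ell)$. One calls $f$ {\it $\ell$-incompressible} if
$\ed(f;\ell)=\dim B$.

These invariants come from \cite{BR97,RY00}. The dependence of the essential
dimension of a torsor on the degree of a base change is studied in
\cite{Shu26}.

In this note we ask which degrees are needed to lower the essential dimension
of an isogeny to a prescribed value. The characteristic of $k$ is arbitrary.

\begin{thm}\label{thm:mult}
Let $A$ be an abelian variety of dimension $g$, let $m\geq 2$, and let
$m_A\colon A\to A$ be multiplication by $m$.
\begin{enumerate}
\item Assume that $m$ is invertible in $k$, and that $m_A$ has essential
dimension $\leq d<g$ after a base change of degree $n$. If $m$ is odd, then
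\[
m^{2(g-d)}\ \big|\ n .
\]
If $m$ is even, then $m^{g-d}\mid n$.
\item $m_A$ is $\ell$-incompressible for every prime $\ell\mid m$, including
$\ell=\chr k$.
\end{enumerate}
\end{thm}

The exponent $2(g-d)$ cannot be raised for any $A$. If $m$ is odd, invertible,
and prime to the degree of some projective embedding of $A$, then $m^{2(g-d)}$
is exactly the greatest common divisor of the possible $n$
(Corollary~\ref{cor:gcd}).

Over $\bC$, part (2) was conjectured by Brosnan \cite[Conjecture 6.1]{FS22}.
Fakhruddin and Saini \cite{FS22} proved it for $g\leq 3$ and a set of primes of
positive density, and Farb, Kisin and Wolfson \cite{FKW24} proved it for all
primes that are large in terms of $A$. Koll\'ar and Zhuang
\cite[Theorem 1]{KZ24} showed that $\ed(m_A)=g$ for all $m\geq 2$ in
characteristic $0$. In the notation of part (1), these results say that
$\ell\mid n$, respectively that $n\neq 1$. We do not know of earlier results
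that give higher powers of $\ell$, or that cover all abelian varieties in
positive characteristic.

The main result applies to every isogeny. For a positive integer $m$, put
$m^\flat=m$ if $m$ is odd and $m^\flat=m/2$ if $m$ is even.

\begin{thm}\label{thm:main}
Let $\alpha\colon A\to A'$ be an isogeny of abelian varieties of dimension $g$.
Write the part of $\ker(\alpha)$ of order invertible in $k$ as
\[
\bZ/m_1\oplus\cdots\oplus\bZ/m_{2g},\qquad m_1\mid m_2\mid\cdots\mid m_{2g}.
\]
Assume that $\alpha$ has essential dimension $\leq d<g$ after a base change of
degree $n$. Then
\[
m_1^\flat\, m_2^\flat\cdots m_{2g-2d}^\flat\ \big|\ n .
\eqno{(\ref{thm:main}.1)}
\]
Moreover, if $m_{2g-2d}$ is even, then so is $n$.
\end{thm}

For all $m_i$ and $d$ there are examples with $n=m_1\cdots m_{2g-2d}$
(Example~\ref{ex:product}), so the odd part of (\ref{thm:main}.1) is optimal.
Let $\rank_\ell(\ker\alpha)$ be the number of $m_i$ that are divisible by
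$\ell$.

\begin{cor}\label{cor:half}
For every isogeny $\alpha$ and every prime $\ell\neq\chr k$,
\[
\ed(\alpha)\geq \ed(\alpha;\ell)\geq \tfrac12\rank_\ell(\ker\alpha).
\]
\end{cor}

In characteristic $0$, \cite[Theorem 2]{KZ24} provides an abelian subvariety
$A_0\subset A$ with
\[
\ed(\alpha)\geq \dim (A/A_0)+\tfrac{\ell-1}{\ell}\rank_\ell(\ker\alpha\cap A_0).
\eqno{(\ref{cor:half}.1)}
\]
As a bound for $\ed(\alpha)$ in characteristic $0$, this is at least as strong
as Corollary~\ref{cor:half}. However, for every odd $\ell$ it becomes false
if $\ed(\alpha)$ is replaced by $\ed(\alpha;\ell)$. For the latter, the
constant $\frac12$ is optimal even for simple complex abelian varieties
(Example~\ref{ex:simple}).

The proof of Theorem~\ref{thm:main} starts from the classes in
$H^1(A',\bZ_\ell)$ that define the cover. Usually one bounds the essential
dimension by showing that a product of such classes survives at the generic
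point, as in \cite{FKW24}. We use instead products that may well vanish at the
generic point, and study their divisibility on the projective variety.

Section~\ref{sec:cup} shows that if a $(\bZ/m)^r$-cover, defined by classes
with coefficients in $\bZ_\ell$, comes from dimension $d$, then the product of
these classes is divisible by $(m^\flat)^{r-2d}$.

This gives nothing for $m=2$. Section~\ref{sec:cyclic} contains a second,
independent argument, which counts the fixed points of a cyclic permutation on
a fiber power. It yields smaller exponents, but it also works at the prime $2$.

The theorems are deduced in Section~\ref{sec:isog}, where we also discuss
their sharpness. We have not determined the optimal power of $2$ in
(\ref{thm:main}.1); see Question~\ref{que:two}. Section~\ref{sec:other} treats
covers of other varieties, including varieties of general type.

Varieties are integral and cohomology is \'etale. Since $k$ is algebraically
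closed, we omit Tate twists.

\section{Cup products and abelian covers}\label{sec:cup}

We first note that the group action descends along with the cover, even if the
cover is disconnected or inseparable.

\begin{lem}\label{lem:descent}
Let $K/k$ be a finitely generated field, and $R$ a finite $K$-algebra that is
defined over a subfield of transcendence degree $d$. Assume that the geometric
points of $R$ form a torsor under a finite abelian group $G$, with monodromy
$\rho\colon\Gal_K\to G$. Then there is a subfield $K_0\subset K$ of
transcendence degree $d$ such that $\rho$ factors through $\Gal_{K_0}$.
\end{lem}

\begin{proof}
Let $K_0$ be the algebraic closure in $K$ of the given subfield. Then
$\Gal_K\to\Gal_{K_0}$ is surjective, and its kernel acts trivially on the
geometric points of $R$.
\end{proof}

The aim of this section is the following.

\begin{prop}\label{prop:cup}
Let $B$ be a smooth projective variety, $m$ a power of a prime
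$\ell\neq\chr k$, and $a_1,\dots,a_r\in H^1(B,\bZ_\ell)$. Assume that the
$(\bZ/m)^r$-cover defined by the $a_i$ has essential dimension $\leq d<r/2$
after a base change of degree $n$. Then
\[
n\cdot a_1\cup\cdots\cup a_r=0\quad\text{in}\quad
H^r\bigl(B,\bZ/(m^\flat)^{r-2d}\bigr).
\]
\end{prop}

The cover is allowed to be disconnected. Set $\mu=m^\flat$. We may assume that
$\mu>1$, so $m\geq3$. The reason for the definition of $m^\flat$ is that
\[
\mu \ \text{ divides both }\ m\ \text{ and }\ \tbinom m2 .
\eqno{(\ref{prop:cup}.1)}
\]
By Kummer theory, the cover is generically pulled back from the $m$th power map
of a torus. We begin with this universal case.

\begin{say}[Koszul complexes on toric varieties]\label{say:koszul}
For a sheaf $F$ with commuting automorphisms $\gamma_1,\dots,\gamma_r$, let
\[
\Kos(F)=F\otimes{\textstyle\bigwedge^\bullet}\bZ^r,\qquad
\partial={\textstyle\sum_i}(\gamma_i-1)\epsilon_i ,
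\]
where $\epsilon_i$ is exterior multiplication by the $i$th basis vector. Each
$\epsilon_i$ is a map of complexes $\Kos(F)\to\Kos(F)[1]$.

Let $P$ be a smooth toric variety with torus $T=\bG_m^r$. The $m$th power map
of $T$ extends to a finite morphism $[m]\colon P\to P$, which is invariant
under $T[m]$. Fix a primitive $m$th root of unity $\zeta\in k$. Let
$\lambda_1,\dots,\lambda_r$ be the standard basis of the cocharacter lattice
$L$, and set $\gamma_i=\lambda_i(\zeta)$. These act on $[m]_*\Lambda$ for
$\Lambda=\bZ/\mu^s$, $s\geq 1$. The constant section $1$ is a $0$-cocycle of
$\Kos([m]_*\Lambda)$, so we get a class
\[
\xi=\epsilon_1\cdots\epsilon_r(1)\in H^r\bigl(P,\Kos([m]_*\Lambda)\bigr).
\]

We use the middle perverse $t$-structure on $D^b_c(P,\Lambda)$, shifted so that
constant sheaves placed in degree $0$ are perverse. Thus a complex has perverse
degrees $\leq 0$ iff its $i$th cohomology sheaf is supported in codimension
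$\geq i$ for every $i$. Perverse cohomology is denoted by $\pH^q$. We need two
standard facts.

First, $f_!$ is $t$-exact if $f$ is finite or an affine open immersion
\cite[4.1.3]{BBD82}. In particular, $M\mapsto [m]_*M$ is an exact functor from
finite $\Lambda$-modules to perverse sheaves.

Second, there is a $t$-exact realization functor from the bounded derived
category of perverse sheaves to $D^b_c(P,\Lambda)$
\cite[3.1.7--3.1.10]{BBD82}. By construction it sends a complex of ordinary
sheaves whose terms are perverse, such as $\Kos([m]_*\Lambda)$, to itself, and
likewise for maps between such complexes.
\end{say}

\begin{lem}\label{lem:local}
Let $F=[m]_*(\bZ/\mu)$. For all $i$ and $q$, the map
\[
\epsilon_i\colon \pH^q(\Kos F)\to\pH^{q+1}(\Kos F)
\]
is zero.
\end{lem}

\begin{proof}
The assertion does not depend on the basis of $L$. Indeed, for another basis we
have $\gamma'_i-1=\sum_jc_{ij}(\gamma_j-1)$ with
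$(c_{ij})\in\mathrm{GL}_r(\bZ[L])$, as one checks for elementary changes of
basis. This matrix identifies the two Koszul complexes, and then the
$\epsilon'_i$ and the $\epsilon_j$ span the same $\bZ[L]$-module of operators.
The assertion is also local on $P$, and every affine toric chart of $P$ is an
invariant open subset of $\bA^r$. So we may assume that $P=\bA^r$, with the
standard basis.

Let first $r=1$. On $\bG_m$, the sheaf $F$ is the local system whose fiber is
the module $M$ of functions $\bZ/m\to\bZ/\mu$. The monodromy acts by
translations, and $\partial$ is the difference operator
$\phi(x)\mapsto\phi(x+1)-\phi(x)$. The stalk of $F$ at $0$ is the submodule of
constant functions. By (\ref{prop:cup}.1), the functions $1$, $x$, $\binom x2$
belong to $M$. Their values at $0,1,2$ show that they are part of a basis. For
$i=0,1,2$, let $M_i$ be the span of the first $i+1$ of them, and let
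$F_i\subset F$ be the subsheaf with generic fiber $M_i$ and with the same stalk
at $0$ as $F$. Consider the complexes
\[
D=[F_1\to F_0]\ \subset\ D^+=[F_2\to F_1]\ \subset\ K=[F\to F]
\]
in degrees $0$ and $1$. Let $J$ be the extension by zero of $\bZ/\mu$ from
$\bG_m$ to $\bA^1$. Then:
\begin{enumerate}
\item[(a)] $\epsilon(D)\subset D^+[1]$, since $\epsilon$ is the identity map
from degree $0$ to degree $1$.
\item[(b)] $D\to D^+$ is a quasi-isomorphism, since
$\partial\colon F_2/F_1\to F_1/F_0$ is an isomorphism.
\item[(c)] $\cH^1(D)$ is supported at $0$, since $\partial M_1=M_0$.
\item[(d)] $K/D\simeq J[-1]$.
\end{enumerate}
To see (d), note that $\partial\colon M/M_1\to M/M_0$ is injective. Moreover
$\partial M$ consists of the functions with sum $0$, and these include $M_0$.
So the sum identifies the cokernel with $\bZ/\mu$.

For general $r$, our complex is the external tensor power $K^{\boxtimes r}$
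over $\bZ/\mu$. The terms of $D$, $D^+$, $K/D$ and $K/D^+$ have free stalks, so
external products with them are exact. We claim that every external product of
copies of $D$ and $J$ is perverse. By (c), its stalk at a point with $c$
vanishing coordinates has cohomology in degrees $\leq c$, so it has perverse
degrees $\leq0$. On the other hand, $F_0$ is constant and $F_1/F_0\cong J$.
Hence the terms of the product are iterated extensions of external products of
constant sheaves and copies of $J$. These are perverse, being extensions by
zero from affine open subsets. As the terms lie in degrees $\geq0$, the product
has perverse degrees $\geq 0$. This proves the claim.

Let $\Phi_q\subset K^{\boxtimes r}$ be the sum of the external products with
$q$ factors equal to $K$ and all other factors equal to $D$. Define $\Phi_q^+$
in the same way using $D^+$. By (b), (d) and the claim, both
$\Phi_q/\Phi_{q-1}$ and $\Phi^+_q/\Phi^+_{q-1}$ are concentrated in perverse
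degree $q$. Therefore $\pH^q(\Phi_q)\to\pH^q(K^{\boxtimes r})$ is surjective,
and $\pH^{q+1}(\Phi^+_q)=0$. By (a), $\epsilon_i$ maps $\Phi_q$ into
$\Phi_q^+[1]$, and the lemma follows.
\end{proof}

To pass from $\mu$ to its powers we use the d\'ecalage functor $\eta$ of
\cite[\S8]{BO78}, which is applied to Koszul complexes in
\cite[\S\S6--7]{BMS18}. Here it is formed in the category of perverse sheaves.

\begin{lem}\label{lem:lift}
Let $\Lambda=\bZ/\mu^s$ and $C=\Kos([m]_*\Lambda)$. There is a morphism
$N\to C$ in $D^b_c(P,\Lambda)$ such that
\begin{enumerate}
\item $\xi$ lies in the image of $H^r(P,N)$, and
\item for every $i$, the sheaf $\cH^i(N)$ is supported on a union of $T$-orbits
of codimension $\geq i-s+1$.
\end{enumerate}
\end{lem}

\begin{proof}
View $C$ as a complex in the abelian category of perverse sheaves. In that
category, define subcomplexes $N\subset N_+\subset C$ by
\[
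N^q=\mu^qC^q\cap\partial^{-1}(\mu^{q+1}C^{q+1}),\qquad
N_+^q=\mu^qC^q+\partial(\mu^{q-1}C^{q-1}).
\]
Put $\mathcal Z=\mu^qC^q\cap\ker\partial$ and
$\mathcal B=\partial(\mu^{q-1}C^{q-1})$. The $q$th cohomology of $N$ is
$\mathcal Z/(\mathcal Z\cap\mathcal B)$, and that of $N_+$ is
$(\mathcal Z+\mathcal B)/\mathcal B$. So $N\to N_+$ is a quasi-isomorphism.

For $q\geq s$ we have $N^q=0$. For $q<s$, the complex $\mu^qC/\mu^{q+1}C$ is
isomorphic to the complex of Lemma~\ref{lem:local}, and $N^q$ is the preimage
of its $q$-cocycles. That lemma says that $\epsilon_i$ maps cocycles to
coboundaries, which means that
\[
\epsilon_i(N^q)\subset\partial(\mu^qC^q)+\mu^{q+1}C^{q+1}=N_+^{q+1}.
\]
Now pass to realizations. The groups $H^*(P,N)$ and $H^*(P,N_+)$ have the same
image in $H^*(P,C)$, so this image is stable under every $\epsilon_i$. It
contains $1$, since the map $\Lambda\to C^0$ is killed by $\partial$ and thus
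factors through $N^0$. This proves (1).

Let $t\in T(k)$. Translation by an $m$th root of $t$ commutes with $T[m]$, so
it gives an isomorphism of complexes $t^*C\cong C$. Hence $t^*N^q\cong N^q$.
As $N^q$ is perverse, $\cH^j(N^q)$ is therefore supported on a union of orbits
of codimension $\geq j$. Since $N$ is an iterated extension of the $N^q[-q]$
for $0\leq q\leq s-1$, we get (2).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cup}]
Let $\phi\colon X\to B$ be the base change and $\pi\colon\tilde X\to X$ the
pulled back cover. By Lemma~\ref{lem:descent} and Kummer theory, the generic
fiber of $\pi$ is the torsor given by equations $x_i^m=f_i$, where
$f_1,\dots,f_r\in k(X)^*$ generate a field of transcendence degree $\leq d$.
Let $Y^\circ\subset T$ be the closure of the image of
$f=(f_1,\dots,f_r)\colon X\dashrightarrow T$.

By \cite[Theorem 1.2]{Tev07}, there is a smooth toric variety $P\supset T$ such
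that the closure $Y$ of $Y^\circ$ is proper and the multiplication map
$T\times Y\to P$ is faithfully flat. The preimage of an orbit $O$ under this
map is $T\times(Y\cap O)$, so
\[
\dim(Y\cap O)\leq d-\codim O.
\eqno{(\ref{prop:cup}.2)}
\]
Replacing $X$ by the normalization of the graph of $f$, we may assume that $X$
is normal and that $f\colon X\to Y$ is a morphism. The $x_i$ define an
equivariant rational map $\tilde f\colon\tilde X\dashrightarrow P$ with
$[m]\circ\tilde f=f\circ\pi$. It is a morphism, because $\tilde X$ is normal
and $[m]$ is finite. For any $\Lambda=\bZ/\mu^s$ we thus get an equivariant map
$f^*[m]_*\Lambda\to\pi_*\Lambda$.

Let $\cF_i$ be the sheaf on $X$ given by the module of locally constant
functions $\bZ_\ell\to\Lambda$, on which $\pi_1(X)$ acts by translations
through $\phi^*a_i$. The difference operator on this module is surjective and
its kernel consists of the constants. So $[\cF_i\to\cF_i]$ is a flat resolution
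of $\Lambda$. The section $1$ in degree $1$ represents $\pm\phi^*a_i$, since it
is the difference of the function $x$. The tensor product of these $r$
resolutions is $\Kos(\cF)$, where $\cF$ is given by the locally constant
functions on $\bZ_\ell^r$. Hence $\Kos(\cF)$ is a resolution of $\Lambda$, in
which $\epsilon_1\cdots\epsilon_r(1)$ represents
$\pm\phi^*(a_1\cup\cdots\cup a_r)$. The functions that factor through
$(\bZ/m)^r$ form the subsheaf $\pi_*\Lambda\subset\cF$, so we have a map of
complexes $f^*C\to\Kos(\cF)$ that preserves $\epsilon_1\cdots\epsilon_r(1)$.
By Lemma~\ref{lem:lift}(1),
\[
\phi^*(a_1\cup\cdots\cup a_r)\in
\operatorname{im}\bigl(H^r(Y,N|_Y)\to H^r(X,\Lambda)\bigr).
\eqno{(\ref{prop:cup}.3)}
\]

Now take $s=r-2d$. Given $i$, put $c=\max\{0,i-s+1\}$. By
Lemma~\ref{lem:lift}(2) and (\ref{prop:cup}.2), the support of $\cH^i(N)|_Y$
has dimension $\leq d-c$. So if $H^j(Y,\cH^i(N)|_Y)\neq0$, then
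\[
i+j\leq(c+s-1)+2(d-c)<r .
\]
Thus $H^r(Y,N|_Y)=0$, and $\phi^*(a_1\cup\cdots\cup a_r)=0$ in
$H^r(X,\Lambda)$. Cap with the fundamental class of $X$ and push forward to
$B$. By the projection formula and Poincar\'e duality on $B$, we get
$n\cdot a_1\cup\cdots\cup a_r=0$.
\end{proof}

\section{Cyclic fiber powers}\label{sec:cyclic}

The second argument rests on the principle that the number of isolated fixed
points of a cyclic group satisfies congruences; compare the last proposition of
\cite{KZ24}. Localization on a cyclic power is familiar from the construction
of Steenrod and Adams operations, see for instance \cite{Nor00}. In our
setting, the point is that the sum of $m$ points of $A$ does not change if all
of them are translated by the same element of $A[m]$.

\begin{say}[The construction]\label{say:power}
Let $m\geq2$ be invertible in $k$, and let $\alpha\colon A\to A'$ be an isogeny
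with kernel $G\subset A[m]$. Let $X\to A'$ be a base change of degree $n$ with
$\ed(\alpha_X)=d<g=\dim A$. By Lemma~\ref{lem:descent}, the $G$-torsor over
$k(X)$ comes from a subfield $K_0$ of transcendence degree $d$. After finite,
purely inseparable extensions of $K_0$ and $k(X)$, we may assume that
$k(X)/K_0$ is separable \cite[Tag 04KM]{Stacks}. This multiplies $n$ by a power
of the characteristic, which does not affect the conclusions below.

Choose a normal projective model $\bar Y$ of $K_0$, and let $Y$ be its
normalization in the torsor; it may be disconnected. We may assume that $X$ is
normal and that $X\to\bar Y$ is a morphism. Then $Z=X\times_{A'}A$ has
$G$-equivariant morphisms $h\colon Z\to A$ and $Z\to Y$. Set
\[
S=(Z\times_Y\cdots\times_YZ)/G\qquad(m\text{ factors}),
\]
where $G$ acts diagonally. Let $\sigma$ be the cyclic permutation of the
factors. Since $mG=0$, there is a projective, $\sigma$-invariant morphism
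\[
\Sigma\colon S\to A,\qquad (z_1,\dots,z_m)\mapsto h(z_1)+\cdots+h(z_m).
\]

Let $\bar Y^\circ\subset\bar Y$ be a smooth, dense open subset over which $Y$
is a $G$-torsor. Let $X^\circ\subset X$ be the dense open set of points over
$\bar Y^\circ$ at which $X\to\bar Y$ is smooth. Over $\bar Y^\circ$, the scheme
$S$ is the $m$th fiber power of $X$. So $S$ is smooth along the diagonal copy
of $X^\circ$, and each nontrivial character of $\langle\sigma\rangle$ occurs in
the normal bundle with multiplicity $g-d$.

Every fixed point of $\sigma$ is represented by $(z,tz,\dots,t^{m-1}z)$ for
some $t\in G$ that fixes the image of $z$ in $Y$. If $z$ lies over $X^\circ$,
then $t=0$. So the fixed points outside the diagonal $X^\circ$ form a set of
dimension $<g$. Hence there is a dense open subset $U\subset A$ such that the
fixed locus of $\sigma$ on $S_U=\Sigma^{-1}(U)$ is an open subset
$X_U\subset X^\circ$, which is finite over $U$.
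\end{say}

\begin{prop}\label{prop:lefschetz}
If $\alpha=m_A$, then $m^{g-d}\mid n$.
\end{prop}

\begin{proof}
In this case $\Sigma\colon X_U\to U$ is the restriction of the given base
change, so it has degree $n$. The representation ring of $\langle\sigma\rangle$
is $\bZ[t]/(t^m-1)$, and its localization at the $m$th cyclotomic polynomial is
the cyclotomic field $\bQ(\omega)$. For a scheme $W$ with an action of
$\sigma$, let $G^\sigma(W)$ be the Grothendieck group of equivariant coherent
sheaves, localized in this way. If $W$ is a variety with trivial action, the
class of the generic fiber defines a $\bQ(\omega)$-linear map
$\tr\colon G^\sigma(W)\to\bQ(\omega)$. Its values on sheaves lie in
$\bZ[\omega]$.

By the concentration theorem \cite[Th\'eor\`eme 2.1]{Tho92}, which needs no
smoothness, the inclusion $i$ of the fixed locus induces an isomorphism
$i_*\colon G^\sigma(X_U)\to G^\sigma(S_U)$. Write $[\cO_{S_U}]=i_*\lambda$.
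Restrict to the smooth locus of $S_U$ and apply $i^*$. The self-intersection
formula gives $1=\lambda\cdot\sum_j(-1)^j[\bigwedge^j\mathcal N^*]$, where
$\mathcal N$ is the normal bundle. Hence
\[
1=\tr(\lambda)\cdot\prod_{j=1}^{m-1}(1-\omega^j)^{g-d}
 =\tr(\lambda)\cdot m^{g-d}.
\]
Pushing forward to $U$, we get
\[
\sum_j(-1)^j\tr\bigl[R^j\Sigma_*\cO_{S_U}\bigr]=n\cdot\tr(\lambda)
=\frac{n}{m^{g-d}} .
\]
The left hand side is an algebraic integer.
\end{proof}

For a smaller kernel, we separate the fixed points using double covers of $A'$.

\begin{prop}\label{prop:two}
If $m=2$ and $G\cong(\bZ/2)^r$ with $r>2d$, then $n$ is even.
\end{prop}

\begin{proof}
Let $U'=2_A^{-1}(U)$ and $S'=S_U\times_UU'$. Points of $S'$ are represented by
triples $(z_1,z_2,c)$ with $h(z_1)+h(z_2)=2c$. The morphism
\[
\tau\colon S'\to A',\qquad \tau(z_1,z_2,c)=\alpha\bigl(h(z_1)-c\bigr)
\]
satisfies $\tau\circ\sigma=-\tau$. On the fixed locus $X_U\times_UU'$ it takes
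values in the subgroup $\Gamma=\alpha(A[2])\cong\bF_2^{2g-r}$ of $A'[2]$. So
the fixed locus is a disjoint union of open and closed pieces $X_x$, indexed by
$x\in\Gamma$. The piece $X_0$ is isomorphic to $h^{-1}(U')$, hence it has
degree $n$ over $U'$.

Set $e=g-d$. Let $\tilde S\to S'$ be the blow-up of the fixed locus, and let
$Q=\tilde S/\sigma$. The double cover $\tilde S\to Q$ is branched along
$E=\coprod_xE_x$, where $E_x$ is a $\bP^{e-1}$-bundle over $X_x$, and $Q$ is
smooth along $E$. The cover is given by a line bundle $\cL$ with
$\cL^2\cong\cO_Q(E)$, which restricts to $\cO(-1)$ on the fibers of
$E_x\to X_x$. Let $u\in H^1(Q\setminus E,\bF_2)$ be its class. The residue of
$u$ along $E$ is $1$. Also $u^2=c_1(\cL)$ on $Q\setminus E$, since both equal
the Bockstein of $u$.

Let $b$ be a nonzero linear form on $A'[2]$. Multiplication by $2$ induces an
\'etale double cover $A'/\ker b\to A'$. The involution $-1$ acts on it, and is
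trivial on the fiber over $x\in A'[2]$ iff $b(x)=0$. Pulling back by $\tau$, we
get a $\sigma$-equivariant \'etale double cover of $\tilde S$. It descends to a
class $w_b\in H^1(Q\setminus E,\bF_2)$, and the other lift of $\sigma$ to this
cover gives $u+w_b$. Thus $w_b$ extends across $E_x$ if $b(x)=0$, and $u+w_b$
extends across $E_x$ if $b(x)=1$. In both cases the extension restricts to zero
on $E_x$, since $\tau$ is constant on $X_x$.

Choose $b_1,\dots,b_{2g-r}$ that restrict to a basis of the dual of $\Gamma$,
and set
\[
\beta=u^{r-2d-1}\prod_{i=1}^{2g-r}(u+w_{b_i})\ \in\
H^{2e-1}(Q\setminus E,\bF_2).
\]
The residue along $E_x$ is linear over the classes that extend across $E_x$. If
$x\neq0$, then $b_i(x)=1$ for some $i$, so the residue of $\beta$ along $E_x$
is zero. Along $E_0$ it equals the residue of
$u^{2e-1}=u\cdot c_1(\cL)^{e-1}$, which is $c_1(\cL)^{e-1}|_{E_0}$. The exact
sequence
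\[
H^{2e-1}(Q\setminus E,\bF_2)\to H^{2e-2}(E,\bF_2)\to H^{2e}(Q,\bF_2)
\]
now shows that $[E_0]\cdot c_1(\cL)^{e-1}=0$ in $H^{2e}(Q,\bF_2)$.

Let $Q_1$ be the union of the irreducible components of $Q$ that meet $E$. A
general scheme-theoretic fiber of $Q_1\to U'$ is proper of dimension $e$, and
the degree of $E_0\cdot\cL^{e-1}$ on it is $\pm n$. So $n$ is even.
\end{proof}

\section{Base changes of isogenies}\label{sec:isog}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $j=2g-2d$. Fix a prime $\ell\mid m_j$, and let $q_i$ be the largest power
of $\ell$ dividing $m_i$. The $\ell$-primary part of $\ker(\alpha)$ is
$T_\ell A'/\alpha(T_\ell A)$. So there is a basis $b_1,\dots,b_{2g}$ of
$H^1(A',\bZ_\ell)$ such that the $\ell$-primary part of the monodromy of
$\alpha$ is given by the classes $b_i\bmod q_i$.

Let $m=q_j$ and $I=\{i\leq j: q_i>1\}$. Consider the $r=|I|+2d$ classes
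\[
a_i=(m/q_i)\,b_i\quad(i\in I),\qquad a_i=b_i\quad(i>j).
\]
Their reductions modulo $m$ factor through the monodromy of $\alpha$. By
Lemma~\ref{lem:descent}, the $(\bZ/m)^r$-cover that they define has essential
dimension $\leq d$ after the given base change. The cohomology of $A'$ is the
exterior algebra on the $b_i$, so Proposition~\ref{prop:cup} says that
\[
(m^\flat)^{|I|}\ \Big|\ n\prod_{i\in I}\frac m{q_i}.
\]
Equivalently, $\prod_{i\leq j}q_i^\flat$ divides $n$. This is the $\ell$-part
of (\ref{thm:main}.1).

If $m_j$ is even, then $\alpha$ factors through an isogeny $A_1\to A'$ with
kernel $(\bZ/2)^r$ for some $r>2d$. By Lemma~\ref{lem:descent}, this isogeny
also has essential dimension $\leq d$ after the base change. So $n$ is even by
Proposition~\ref{prop:two}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:half}]
If $2d<\rank_\ell(\ker\alpha)$, then $\ell\mid m_{2g-2d}$. By
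Theorem~\ref{thm:main}, a base change that lowers the essential dimension to
$d$ has degree divisible by $\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
Part (1) follows from Theorem~\ref{thm:main} for odd $m$, and from
Proposition~\ref{prop:lefschetz} for even $m$. Part (2) for $\ell\neq\chr k$
follows from Corollary~\ref{cor:half}.

Let $\ell=\chr k$, and let $X\to A$ be a base change of degree prime to $\ell$.
It is separable, so the generic fiber of $(m_A)_X$ is given by a reduced
algebra $R$ over $K=k(X)$. The differential of $m_A$ is zero, so $\Omega_{R/K}$
is free of rank $g$. Suppose that $R=R_0\otimes_{K_0}K$, where $K_0$ has
transcendence degree $d$. Then $R_0$ is a product of function fields of
transcendence degree $d$ over the perfect field $k$. Hence $\Omega_{R_0/K_0}$
is generated by $d$ elements, and so is $\Omega_{R/K}$. Thus $d\geq g$.
\end{proof}

Next we discuss when the bounds are attained.

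\begin{expl}\label{ex:product}
Given $m_1\mid\cdots\mid m_{2g}$ invertible in $k$, choose isogenies of
elliptic curves $\alpha_i$ with kernels $\bZ/m_{2i-1}\oplus\bZ/m_{2i}$, and let
$\alpha=\alpha_1\times\cdots\times\alpha_g$. The base change
$\alpha_1\times\cdots\times\alpha_{g-d}\times\mathrm{id}$ has degree
$m_1\cdots m_{2g-2d}$. After it, $\alpha$ is pulled back from a cover of the
last $d$ factors.
\end{expl}

The following construction does not need abelian subvarieties.

\begin{lem}\label{lem:upper}
Let $\alpha\colon A\to A'$ be an isogeny of abelian varieties of dimension $g$.
Let $Y\subset A'$ and $V\subset A$ be subvarieties of dimensions $d$ and $g-d$
such that $n=(Y\cdot\alpha_*V)$ is nonzero. Then $\alpha$ has essential
dimension $\leq d$ after a base change of degree $n$.
\end{lem}

\begin{proof}
The map $Y\times V\to A'$ given by $(y,v)\mapsto y-\alpha(v)$ has degree $n$.
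The pull-back of $\alpha$ is
$\{(y,v,a):\alpha(a+v)=y\}\cong\alpha^{-1}(Y)\times V$, which comes from $Y$.
\end{proof}

\begin{cor}\label{cor:gcd}
Let $A\subset\bP^N$ be an abelian variety of dimension $g$. Let $m$ be odd,
invertible in $k$ and prime to $\deg A$. For $0\leq d<g$, the degrees of the
base changes after which $m_A$ has essential dimension $\leq d$ have greatest
common divisor $m^{2(g-d)}$.
\end{cor}

\begin{proof}
These degrees are divisible by $m^{2(g-d)}$ by Theorem~\ref{thm:mult}. The
degree $m^{2g}$ occurs, using $m_A$ itself. For $d>0$, Lemma~\ref{lem:upper}
applied to general linear sections shows that $m^{2(g-d)}\deg A$ also occurs.
\end{proof}

\begin{expl}\label{ex:simple}
Let $q=2g+1$ be a prime and $J$ the Jacobian of the complex curve $y^2=x^q+1$.
It is simple \cite[\S8.4]{Shi98}. The ring $\cO=\bZ[\zeta_q+\zeta_q^{-1}]$ acts
on $J$ by endomorphisms that are symmetric for the principal polarization
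$\theta$. We claim that
\[
\ed(\alpha;\ell)=\tfrac12\rank_\ell(\ker\alpha)
\]
for every nonzero $\alpha\in\cO$ and every prime $\ell\neq q$.

The $\cO$-module $H_1(J,\bZ)$ is projective of rank $2$, so
$\rank_\ell(\ker\alpha)=2d$ with $d=\dim_{\bF_\ell}\cO/(\alpha,\ell)$. Since
$\ell$ is unramified in $\cO$, exactly $g-d$ of the conjugates
$\alpha_1,\dots,\alpha_g\in\bar\bQ_\ell$ of $\alpha$ are units. Let
$W_i\subset J$ be the image of the $i$th symmetric power of the curve.
Poincar\'e's formula, in an orthonormal basis of eigenvectors of $\alpha$,
gives
\[
(W_d\cdot\alpha_*W_{g-d})
=\frac{(\alpha^*\theta)^{g-d}}{(g-d)!}\cdot\frac{\theta^d}{d!}
=\sum_{|I|=g-d}\ \prod_{i\in I}\alpha_i^2 .
\]
Exactly one summand is a unit, so this integer is prime to $\ell$. The claim
follows from Lemma~\ref{lem:upper} and Corollary~\ref{cor:half}.

Given $\ell$, take $q\equiv1\bmod 4\ell$. Then $\sqrt q\in\cO$, and $\ell$
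splits in $\bQ(\sqrt q)$. Let $\alpha$ be an integer of $\bQ(\sqrt q)$ that
lies in just one of the two primes over $\ell$. Then
$\rank_\ell(\ker\alpha)=g$ and $\ed(\alpha;\ell)=g/2$. Since $J$ is simple,
the right hand side of (\ref{cor:half}.1) is at least $\frac{\ell-1}{\ell}g$.
So for odd $\ell$, that inequality fails for $\ed(\alpha;\ell)$.
\end{expl}

For supersingular abelian varieties, Corollary~\ref{cor:half} determines the
essential dimension itself. Unlike in \cite[Corollary 3]{KZ24}, small primes
may divide the degree.

\begin{cor}
Let $\alpha\colon A\to A'$ be an isogeny of supersingular abelian varieties
whose degree is invertible in $k$. If $r$ is the least number of generators of
$\ker(\alpha)$, then $\ed(\alpha)=\lceil r/2\rceil$.
\end{cor}

\begin{proof}
Set $d=\lceil r/2\rceil$ and $m=\deg\alpha$. Corollary~\ref{cor:half} gives
$\ed(\alpha)\geq d$. Let $E$ be a supersingular elliptic curve. The group
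$\Hom(A,E)$ has rank $4\dim A$, so the injection
$\Hom(A,E)/m\to\Hom(A[m],E[m])$ is bijective. An embedding
$\ker(\alpha)\to E^d[m]$ extends to a homomorphism on $A[m]$, since $\bZ/m$ is
self-injective, and thus to some $\psi\colon A\to E^d$. Then $\alpha$ is the
pull-back of $E^d\to E^d/\psi(\ker\alpha)$.
\end{proof}

The loss of a factor $2$ for each even $m_i$ in (\ref{thm:main}.1) comes from
(\ref{prop:cup}.1). Section~\ref{sec:cyclic} recovers only part of it, and we
leave the following open.

\begin{que}\label{que:two}
In Theorem~\ref{thm:main}, is $n$ always divisible by $m_1\cdots m_{2g-2d}$?
In particular, does $4^{g-d}$ divide $n$ when $\alpha=2_A$?
\end{que}

\section{Covers of other varieties}\label{sec:other}

Koll\'ar and Zhuang ask in \cite[\S4]{KZ24} for an extension of their arguments
to varieties of general type. Proposition~\ref{prop:cup} applies to any smooth
projective base, and gives the following.

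\begin{cor}\label{cor:albanese}
Let $\psi\colon B\to A$ be a morphism from a smooth projective variety to an
abelian variety, $\cL$ a line bundle on $A$, and $\ell\neq\chr k$ an odd prime.
Let $f$ be the pull-back of $\ell_A$ to $B$. If $\psi^*c_1(\cL)^j\neq0$ in
$H^{2j}(B,\bF_\ell)$, then $\ed(f;\ell)\geq j$. In particular, $f$ is
$\ell$-incompressible if $\ell$ does not divide $(\psi^*\cL)^{\dim B}$.
\end{cor}

\begin{proof}
The class $c_1(\cL)^j$ is a sum of products of $2j$ elements of
$H^1(A,\bZ_\ell)$. One of these products has nonzero image in
$H^{2j}(B,\bF_\ell)$. Apply Lemma~\ref{lem:descent} and
Proposition~\ref{prop:cup} to its factors, with $m=\ell$.
\end{proof}

For complex varieties of maximal Albanese dimension and large $\ell$, the
$\ell$-incompressibility of the mod $\ell$ homology cover is
\cite[Theorem 1]{FKW24}, where the excluded primes are described through
reduction modulo $\ell$. Corollary~\ref{cor:albanese} describes them by an
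intersection number, and holds in any characteristic.

Finally, for odd $\ell$ the same proof connects our bound with the usual
criterion of nonvanishing at the generic point.

\begin{prop}\label{prop:coniveau}
Let $B$ be a smooth projective variety, $\ell\neq\chr k$ an odd prime, and
$a_1,\dots,a_r\in H^1(B,\bZ_\ell)$. Assume that the $(\bZ/\ell)^r$-cover
defined by the $a_i$ has essential dimension $\leq d<r$ after a base change of
degree prime to $\ell$. Then $a_1\cup\cdots\cup a_r\in H^r(B,\bF_\ell)$
vanishes outside a closed subset of codimension $\geq r-d$.
\end{prop}

\begin{proof}
Follow the proof of Proposition~\ref{prop:cup} up to (\ref{prop:cup}.3), with
$m=\ell$ and $s=1$. The properties of $P$ persist under proper toric
modifications \cite[Proposition 2.5]{Tev07}, so we may take $P$
quasi-projective. Then $Y$ is projective. Let $Y'\subset Y$ be the complement
of the intersection of $r-d$ general hyperplanes. It is a union of $r-d$ affine
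open sets, and $\cH^i(N)|_Y$ is supported in dimension $\leq d-i$. By Artin
vanishing, $H^j(Y',\cH^i(N))=0$ for $j\geq(d-i)+(r-d)$. So $H^r(Y',N)=0$, and
the pull-back of the cup product vanishes on $f^{-1}(Y')$. The complement of
this open set has codimension $\geq r-d$ in $X$. Remove its image from $B$ and
push forward as before.
\end{proof}

In particular, if equality $\ed(\alpha;\ell)=\frac12\rank_\ell(\ker\alpha)$
holds for an odd $\ell$, then the product of a basis of
$\ker\bigl(H^1(A',\bF_\ell)\to H^1(A,\bF_\ell)\bigr)$ is the class of an
algebraic cycle modulo $\ell$.

\end{document}
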